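\documentclass[12pt]{article}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\N}[1]{\left\|#1\right\|}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\de}{{\rm d}}
\newcommand{\ee}{\mathbf e}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}

\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\Huge\bf Measure rigidity for sparse\\[1ex] sets of primes}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

We fix once and for all an increasing sequence $(q_n)_{n\geq 1}$ of
integers $\geq 2$ which are powers of pairwise distinct primes. We assume
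that it grows at most exponentially: for some constant $C$,
\begin{equation}\label{growth}
\log q_n\leq Cn\qquad(n\geq 1).
\end{equation}
For instance, $q_n$ may be any prime between $2^n$ and $2^{n+1}$. Let
$\Sigma$ be the multiplicative semigroup generated by $1$ and the $q_n$. It
acts by multiplication on the circle $\T=\R/\Z$, and a Borel measure on
$\T$ will be called invariant if it is preserved by this action.

Lebesgue measure is invariant. If $M\geq 1$ is prime to all the $q_n$, let
$G_M$ be the subgroup of $(\Z/M\Z)^*$ which they generate. For $a$ prime to
$M$, the uniform measure on $\{ag/M\mid g\in G_M\}$ is also invariant, and
we call it periodic. Our main result is the

\begin{Thm}\label{main}
Every invariant probability measure on $\T$ is a countable convex
combination of Lebesgue measure and periodic measures. In particular, if a
set of primes has at least $c\log N$ elements below $N$, for some $c>0$ and
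all large $N$, then Lebesgue measure is the only non-atomic probability
measure preserved by all its elements.
\end{Thm}

No assumption of entropy, ergodicity or mixing is made. Furstenberg's
conjecture, which grew out of \cite{Fur}, predicts this classification for
every semigroup containing two multiplicatively independent integers.
Rudolph \cite{Rud} and Johnson \cite{Joh} proved it for ergodic measures of
positive entropy. For recent work on the zero entropy case, see Hochman
\cite{Hoc} and Burton and Juschenko \cite{BJ}. The most general result
known to us with no hypothesis on the measure is that of Einsiedler and
Fish \cite{EF}, who proved the conjecture for semigroups having at least
$N^c$ elements below $N$. They show that so many multipliers force the
entropy to be positive, in the spirit of Bourgain and Lindenstrauss
\cite{BL}. Huang \cite{Hua} treated some much smaller semigroups, built
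from integers of the special form $p^j+l$, for measures which are ergodic
under multiplication by $p$ alone.

When $q_n\geq 2^n$, our semigroup has only $\exp(O(\sqrt{\log N}))$
elements below $N$, far too few for a count of multipliers to produce
entropy, and its generators need not have any additive structure. We do not
settle the conjecture for finitely generated semigroups. The proof also
uses the fact that each $q_n$ has a single prime factor.

Theorem \ref{main} has a consequence for finite orbits. Set
$\ee(x)=\exp(2\pi ix)$. We will prove the

\begin{Thm}\label{finite}
As $M$ tends to infinity among the integers prime to all the $q_n$, the
periodic measures of denominator $M$ converge to Lebesgue measure. In
particular,
$$\max_{(a,M)=1}\ \frac{1}{\abs{G_M}}\Big|\sum_{g\in G_M}\ee(ag/M)\Big|
\longrightarrow 0.$$
\end{Thm}

Counting the elements of $\Sigma$ below $M$ only guarantees
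$\abs{G_M}\geq\exp(c\sqrt{\log M})$. By comparison, for an arbitrary
subgroup and a prime modulus, the sum-product method gives cancellation
when the order is at least $M^\varepsilon$ \cite{BGK}, or at least
$M^{A/\log\log M}$ with $A$ large \cite{Bou}.

The starting point of this work is Quint's paper \cite{Qui} on Ledrappier's
three-dot system, an analogue in characteristic $2$ of multiplication by
$2$ and $3$. Having in view the classification of its invariant measures,
Quint studied a homoclinic point of the origin. This configuration vanishes
on a half-plane, and its support is the Pascal graph. We study points of
the same kind on the circle, and show that they govern the invariant
measures.

Here is how. A measure of zero entropy is almost carried by a set $U$ of
box dimension zero. The orbit of the difference of two typical points
therefore spends most of its time in the small set $U-U$. If the two points
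are close, this orbit stays near $0$ until one divides by too high a power
of some $q_n$. We prove that, at a suitable distance beyond this boundary,
the orbit is too spread out to stay in $U-U$. One case is a counting
argument, as in the work of Host \cite{Hos} and Lindenstrauss \cite{Lin}.
The other case rests on the fact that multiplication becomes additive near
$1$ modulo a prime power, a device going back to Postnikov \cite{Pos}. It
plays the part of the drift between nearby orbits in Ratner's work
\cite{Rat}. A maximal inequality of Rota \cite{Rot}, whose constant does
not depend on the number of generators, lets us examine all the boundaries
at once. It follows that nearby typical points have the same inverse
branches for a very long time. Comparing two filtrations then shows that
the measure has an atom.

The paper is organized as follows.

Section \ref{prelim} contains the reduction to zero entropy, the
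description of the natural extension and the maximal inequality.

Sections \ref{nearzero} and \ref{torsion} are purely arithmetic. In Section
\ref{nearzero}, we show that random products of the $q_n$ rarely bring a
torsion point close to $0$. In Section \ref{torsion}, we deduce that they
move torsion points of suitable order away from any set of box dimension
zero.

In Section \ref{branches}, we apply this to pairs of typical points. Theorem
\ref{main} is proved in Section \ref{measures} and Theorem \ref{finite} in
Section \ref{orbits}. Section \ref{threedot} briefly returns to the
three-dot system.

\section{Dynamical preliminaries}
\label{prelim}

We write $\N{x}$ for the distance from $x\in\T$ to $0$, and we use the same
letter for a real number and its class in $\T$. Set $\Pi_0=1$ and
$\Pi_n=q_1\cdots q_n$. Since $(q_n)$ is increasing, we have $\Pi_n\geq n!$,
and $\Pi_d\leq\Pi_n^{d/n}$ for $d\leq n$.

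For a compact set $K\subset\T$, let $\mathcal N(K,r)$ be the least number
of closed arcs of length $r$ which cover $K$. We say that $K$ is thin if
$\log\mathcal N(K,r)=o(\log(1/r))$ as $r\to 0$. A thin set has Lebesgue
measure zero, and if $U$ is thin, so is $U-U$. We say that a probability
measure is thin if it gives thin sets a mass arbitrarily close to $1$.

Rudolph's theorem \cite{Rud} states that, if $a,b\geq 2$ are coprime, a
probability measure which is invariant and ergodic under the semigroup
generated by $a$ and $b$ either is Lebesgue measure or has zero entropy for
multiplication by $a$. It gives the

\begin{Lem}\label{reduction}
Every invariant probability measure is a countable convex combination of
periodic measures, Lebesgue measure and at most one thin non-atomic
invariant probability measure.
\end{Lem}

\begin{proof}
Multiplication by $q_n$ is finite-to-one, so the atomic and non-atomic
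parts of an invariant measure are invariant. By Poincar\'e recurrence,
every atom is periodic under every $q_n$. It is therefore rational, with
denominator prime to all the $q_n$, and the mass is constant along its
orbit. Thus the atomic part is a combination of periodic measures.

Decompose the non-atomic part into ergodic components for $q_1$ and $q_2$.
By Rudolph's theorem, it is the sum of a multiple of Lebesgue measure and
of a measure $\mu$ of zero entropy for $q_1$. As a difference of invariant
measures, $\mu$ is invariant. If $\mu\neq 0$, normalize it, and let
$J_k(x)$ be the arc $[a/q_1^k,(a+1)/q_1^k)$ containing $x$. By the
Shannon--McMillan--Breiman theorem, $-\frac1k\log\mu(J_k(x))$ converges
almost everywhere to a non-negative function of integral zero. By Egorov's
theorem, it tends to $0$ uniformly on compact sets $U$ of mass arbitrarily
close to $1$. Such a set meets only $e^{o(k)}$ of the arcs of length
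$q_1^{-k}$, so it is thin.
\end{proof}

Let $\Lambda\subset\mathbb Q_+^*$ be the group generated by $\Sigma$. Each
of its elements is written uniquely as $\gamma=\prod_iq_i^{v_i(\gamma)}$.
The natural extension of the circle is the compact group
$$\Omega=\{x=(x_\gamma)\in\T^\Lambda\mid x_{r\gamma}=rx_\gamma
\text{ for all }r\in\Sigma,\ \gamma\in\Lambda\},$$
on which $\Lambda$ acts by $(\gamma x)_{\gamma'}=x_{\gamma\gamma'}$. It is
the inverse limit of the circles with coordinates $x_{1/Q}$, $Q\in\Sigma$.
Hence, for every invariant probability measure $\mu$, there is a unique
probability measure $\bar\mu$ on $\Omega$ under which every coordinate has
law $\mu$, and $\bar\mu$ is $\Lambda$-invariant.

A point of $\Omega$ is the sum of a real part and of points which vanish on
half-spaces of $\Lambda$. More precisely, we have the

\begin{Lem}\label{leaves}
Let $y\in\Omega$ and let $u$ be a real number with $y_1=u$ in $\T$. There
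are points $y^{(i)}\in\Omega$ and elements
$t_i\in\{0,1,2,\ldots,\infty\}$, for $i\geq 1$, such that
$$y_\gamma=\gamma u+\sum_{i\geq 1}y^{(i)}_\gamma\qquad(\gamma\in\Lambda),$$
with the following properties.
\begin{enumerate}
\item[(i)] If $v_i(\gamma)\geq-t_i$, then $y_\gamma^{(i)}=0$.
\item[(ii)] If $v_i(\gamma)=-t_i-s$ with $s\geq 1$, the order of
$y^{(i)}_\gamma$ divides $q_i^s$ and is divisible by $q_i^{s-1}$.
\end{enumerate}
\end{Lem}

\begin{proof}
The point $y'=(y_\gamma-\gamma u)_\gamma$ belongs to $\Omega$ and $y'_1=0$,
so $y'_\gamma$ is killed by the denominator of $\gamma$. Let $p_i$ be the
prime dividing $q_i$, and let $y_\gamma^{(i)}$ be the $p_i$-primary
component of $y'_\gamma$. Then $y^{(i)}\in\Omega$ and the decomposition
holds. Multiplication by an integer prime to $p_i$ preserves the order of a
$p_i$-primary element, so the order of $y^{(i)}_\gamma$ depends only on
$v_i(\gamma)$. Let $t_i$ be the supremum of the integers $t\geq 0$ such
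that $y^{(i)}$ vanishes at $q_i^{-t}$. This gives (i). In case (ii), the
order of $y^{(i)}_\gamma$ divides $q_i^s$ but not $q_i^{s-1}$. As all these
numbers are powers of $p_i$, it is a multiple of $q_i^{s-1}$.
\end{proof}

The symbols $\PP$ and $\EE$ will refer to auxiliary random variables. The
next lemma is a case of Rota's theorem \cite{Rot}, and we recall its proof.

\begin{Lem}\label{maximal}
Let $\mu$ be an invariant probability measure. Let $g_i,g'_i$, $i\geq 1$,
be independent random elements of $\Lambda$, where $g'_i$ has the same law
as $g_i$. Fix $\gamma_0\in\Lambda$ and set
$\gamma_N=\gamma_0\prod_{i\leq N}g_i/g'_i$. For every Borel set
$V\subset\T$ and every $c>0$,
$$\bar\mu\Big\{x\ \Big|\ \sup_N\PP(x_{\gamma_N}\in V)>c\Big\}
\leq 4\mu(V)/c^2.$$
\end{Lem}

\begin{proof}
Set $f(x)=1_V(x_{\gamma_0})$, $h_N=g_1\cdots g_N$ and
$f_N(x)=\EE f(h_N^{-1}x)$. Now let $x$ be random with law $\bar\mu$,
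independent of the $g_i$. The $\sigma$-algebras $\mathcal F_N$ generated by
$h_Nx,g_{N+1},g_{N+2},\ldots$ decrease with $N$. Since $\bar\mu$ is
invariant, $h_N$ is independent of $\mathcal F_N$, and so
$\EE(f(x)\mid\mathcal F_N)=f_N(h_Nx)$. By Doob's inequality,
$F=\sup_Nf_N(h_Nx)$ satisfies $\EE F^2\leq 4\mu(V)$. The probability in the
statement equals $\EE(f_N(h_Nx)\mid x)$, which is at most $\EE(F\mid x)$.
Chebyshev's inequality concludes the proof.
\end{proof}

\section{Random products near the origin}
\label{nearzero}

For a finite set $A$ of positive integers, write $q_A=\prod_{i\in A}q_i$.
By a random product of level $d$, we mean $q_A$, where $A$ is uniformly
distributed among the subsets of $\{1,\ldots,d\}$. The aim of this section
is the

\begin{Prop}\label{nonconc}
For every $\delta>0$, there is $0<\varepsilon<\frac12$ with the following
property. Let $d\geq 1$ and let $z\neq 0$ be a torsion point of $\T$ whose
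order is prime to $\Pi_d$ and at most $\Pi_{\lfloor d/8\rfloor}$. If
$\beta$ is a random product of level $d$, then
$\PP(\N{\beta z}\leq\varepsilon)\leq\delta$.
\end{Prop}

Coprimality enters through the elementary

\begin{Lem}\label{roots}
Let $w\in\T$ and $u,u'\in\R$.
\begin{enumerate}
\item[(i)] Let $r$ be the product of pairwise coprime positive integers
$r_1,\ldots,r_k$, with $k\geq 1$. If $(r/r_i)w=u/r_i$ in $\T$ for every
$i$, then $w=u/r$.
\item[(ii)] Let $r,r'$ be coprime positive integers. If $rw=u$ and $r'w=u'$
in $\T$, and $\abs{r'u}+\abs{ru'}<1$, then $w=u/r$.
\end{enumerate}
\end{Lem}

\begin{proof}
In (i), the point $w-u/r$ is killed by the integers $r/r_i$, whose greatest
common divisor is $1$. In (ii), $r'u-ru'$ is an integer of absolute value
less than $1$, so it vanishes. Hence $w-u/r$ is killed by $r$ and by $r'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{nonconc}]
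By \eqref{growth} and the bound $\Pi_n\geq n!$, we can choose an integer
$d_0\geq\max(16,144/\delta)$ such that $\Pi_{\lceil n/8\rceil}\geq q_{2n}$
for all $n\geq d_0$. Set $\varepsilon=1/(4\Pi_{d_0})$, and let $M$ be the
order of $z$. For $A\subset\{1,\ldots,d\}$, the point $q_Az$ has order $M$,
and so
\begin{equation}\label{liouville}
\N{q_Az}\geq 1/M.
\end{equation}
This settles the case $d<d_0$. Otherwise, set $d_k=2^kd_0$ and let $\kappa$
be the largest index with $d_\kappa\leq d$.

By Chebyshev's inequality, the condition
\begin{equation}\label{typical}
\abs{A\cap[1,d_k]}\geq\tfrac38d_k+1\qquad(0\leq k\leq\kappa)
\end{equation}
fails with probability at most $\sum_k64/d_k\leq 128/d_0$. Let $\mathcal S$
be the family of sets $A$ which satisfy \eqref{typical} and
$\N{q_Az}\leq\varepsilon$. It suffices to show that $\mathcal S$ has
probability at most $16/d_0$.

For $A\in\mathcal S$, let $u_A\in[-\varepsilon,\varepsilon]$ represent
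$q_Az$. Say that $i\in A$ is regular for $A$ if
$q_{A\setminus\{i\}}z=u_A/q_i$, and singular otherwise. By Lemma
\ref{roots}(i), for every set $B\subset A$ of regular indices,
\begin{equation}\label{remove}
q_{A\setminus B}z=u_A/q_B.
\end{equation}
By \eqref{liouville}, this forces $q_B<M\leq\Pi_{\lfloor d/8\rfloor}$,
hence $\abs B<d/8<d_\kappa/4$. Therefore $A\cap[1,d_\kappa]$ contains more
than $d_\kappa/8$ singular indices. We may thus partition $\mathcal S$ into
families $\mathcal S_0,\ldots,\mathcal S_\kappa$, according to the least
$k$ for which $A\cap[1,d_k]$ contains more than $d_k/8$ singular indices.

Fix $k$, and consider the pairs $(A,i)$ with $A\in\mathcal S_k$,
$i\leq d_k$ and $i$ singular for $A$. We claim that the map
$(A,i)\mapsto A\setminus\{i\}$ is injective on them. Suppose that $(A,i)$
and $(A',i')$ have the same image $D$, with $i\neq i'$. If $k=0$, let
$B=\emptyset$. If $k\geq 1$, let $B$ be the set of elements of
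$D\cap[1,d_{k-1}]$ which are regular for both $A$ and $A'$. By
\eqref{typical} and the minimality of $k$, we then have
$\abs B\geq d_{k-1}/8$, so that $q_B\geq q_{d_k}$. In both cases,
$\varepsilon q_{d_k}/q_B\leq\frac14$. By \eqref{remove}, the point
$w=q_{D\setminus B}z$ satisfies
$$q_iw=u_A/q_B,\qquad q_{i'}w=u_{A'}/q_B.$$
Lemma \ref{roots}(ii) gives $w=u_A/(q_Bq_i)$. Multiplying by $q_B$, we find
that $i$ is regular for $A$, a contradiction.

The claim gives $\abs{\mathcal S_k}\,d_k/8\leq 2^d$. Hence $\mathcal S$ has
probability at most $\sum_k8/d_k\leq 16/d_0$.
\end{proof}

\section{Torsion points and thin sets}
\label{torsion}

We now let random products of $q_1,\ldots,q_{n-1}$ act on points whose
order divides a power of $q_n$. We cannot treat all powers. However, one
well-chosen range of exponents for each $n$ will be enough, and it is
provided by the

\begin{Prop}\label{spread}
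Let $K\subset\T$ be thin and let $0<\eta\leq\frac1{20}$. There are integers
$m,n_0\geq 1$ and, for each $n>n_0$, an integer $j_n\geq m+1$ with
$q_n^{j_n}\leq\Pi_n^\eta$, such that the following holds. Let
$\beta_0,\ldots,\beta_m$ be independent random products of level $n-1$, and
let $w\in\T$ be a point whose order divides $q_n^{4j_n}$ and is divisible
by $q_n^{3j_n}$. Then
$$\PP\left(\dist(\beta_0\beta_1\cdots\beta_mw,K)\leq q_n^{-4j_n}\right)
\leq\tfrac12.$$
\end{Prop}

The exponent $j_n$ will be chosen by looking at the entropy of a random
product modulo powers of $q_n$. To pass from entropy to probabilities, we
need the

\begin{Lem}\label{variance}
Let $g_1,\ldots,g_d$ be elements of an abelian group, and let $A$ be a
uniformly distributed subset of $\{1,\ldots,d\}$. Set
$g_A=\prod_{i\in A}g_i$, $p(g)=\PP(g_A=g)$ and $I(A)=-\log p(g_A)$. Then
$\Var I\leq d$.
\end{Lem}

\begin{proof}
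Write $A^i$ for the symmetric difference of $A$ and $\{i\}$. The
Poincar\'e inequality on the discrete cube (see \cite[Chapter 3]{BLM})
reads
$$\Var I\leq\frac14\sum_i\EE\big(I(A^i)-I(A)\big)^2
=\frac12\sum_i\EE\big(I(A^i)-I(A)\big)_+^2.$$
Among the sets $B$ with $g_B=g_A$, let $r_i(A)$ be the proportion of those
with $B\cap\{i\}=A\cap\{i\}$. For these sets, $g_{B^i}=g_{A^i}$. Hence
$p(g_{A^i})\geq r_i(A)p(g_A)$, that is, $I(A^i)-I(A)\leq-\log r_i(A)$. The
conditional expectation of $\log^2r_i(A)$ given $g_A$ is of the form
$r\log^2r+(1-r)\log^2(1-r)$, which is at most $8/e^2<2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{spread}]
We first choose $m$. As $K$ is compact and has Lebesgue measure zero, there
is a non-negative trigonometric polynomial
$\varphi(x)=\sum_{\abs h\leq h_0}a_h\ee(hx)$ with $a_0\leq\frac14$ and
$\varphi\geq 1$ on a neighbourhood of $K$. Choose $\delta>0$ with
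$2\sqrt\delta\sum_h\abs{a_h}\leq\frac14$. Let $\varepsilon$ be given by
Proposition \ref{nonconc}, and choose $m$ with
\begin{equation}\label{choicem}
4/m+(\cos\pi\varepsilon)^{m/8}\leq 2\delta.
\end{equation}

From now on $n$ is large, in terms of the preceding data only. Set $q=q_n$
and $d=\lfloor\eta n\rfloor$. Condition on the factors of index greater
than $d$ in $\beta_1,\ldots,\beta_m$, and absorb them into $w$. This does
not change the order of $w$. We are reduced to studying
$$W=\beta_0\xi_1\cdots\xi_mw,$$
where $\beta_0$ has level $n-1$, the $\xi_b$ have level $d$, and all are
independent.

Let $\xi$ be a random product of level $d$. For $s\geq 1$, let $I_s$ be
minus the logarithm of the probability of the class of $\xi$ modulo $q^s$,
and let $H(s)=\EE I_s$. These quantities are non-decreasing in $s$, and
$H(s)=d\log 2$ as soon as $q^s\geq\Pi_d$. By Lemma \ref{variance},
$\Var I_s\leq d$. We distinguish two cases.

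\medskip
\noindent{\em First case: $H(2m+2)\geq d/4$.} Take $j_n=j=m+1$. By
\eqref{growth}, $q^j\leq e^{Cjn}\leq\Pi_n^\eta$ for large $n$. The point
$W$ is a multiple of $q^{-4j}$. Since $K$ is thin, the number of such
multiples within distance $q^{-4j}$ of $K$ is at most
$$4\mathcal N(K,q^{-4j})\leq 4\mathcal N(K,e^{-4Cjn})=e^{o(n)}.$$
Once $\beta_0,\xi_2,\ldots,\xi_m$ are fixed, $W$ determines the class of
$\xi_1$ modulo $q^{2j}$, because $q^{2j}$ divides the order of $w$. By
Chebyshev's inequality, the classes of probability greater than $e^{-d/8}$
have total probability at most $64/d$. Hence
$$\PP(\dist(W,K)\leq q^{-4j})\leq 64/d+e^{o(n)}e^{-d/8},$$
which is at most $\frac12$ for large $n$.

\medskip
\noindent{\em Second case: $H(2m+2)<d/4$.} Set $s_0=m+1$ and
$s_{k+1}=\lfloor 3s_k/2\rfloor$, and let $\kappa$ be the least index with
$q^{2s_\kappa}\geq\Pi_d$. We have $\kappa\geq 1$, and $\kappa=O(\log n)$ by
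\eqref{growth}. Since $2s_{k+1}\leq 3s_k$,
$$\sum_{k<\kappa}\big(H(3s_k)-H(2s_k)\big)\geq d\log 2-d/4\geq d/3.$$
We take for $j_n=j$ one of the $s_k$, $k<\kappa$, for which
$H(3j)-H(2j)\geq d/(3\kappa)$. Then $q^{2j}<\Pi_d$, so that
$q^j\leq\Pi_n^\eta$ and, for large $n$,
\begin{equation}\label{ordersmall}
q^{4j}\leq\Pi_d^2\leq\Pi_{2d}\leq\Pi_{\lfloor(n-1)/8\rfloor}.
\end{equation}
The non-negative variable $\Delta=I_{3j}-I_{2j}$ has mean at least
$d/(3\kappa)$ and variance at most $4d$. By Chebyshev's inequality,
$\EE e^{-\Delta}\leq\frac12$ for large $n$.

Let $\rho_b$ be the least positive residue of $\xi_b$ modulo $q^{2j}$, and
let $\xi'_b$ be a conditionally independent copy of $\xi_b$ given $\rho_b$.
We take the pairs $(\xi_b,\xi'_b)$ independent of each other and of
$\beta_0$. The probability that $\xi_b\equiv\xi'_b$ modulo $q^{3j}$ is
exactly $\EE e^{-\Delta}$. Thus the set
$$B=\{1\leq b\leq m\mid\xi_b\not\equiv\xi'_b\bmod q^{3j}\}$$
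contains each index independently with probability at least $\frac12$, and
$\PP(\abs B<m/4)\leq 4/m$.

Each $\xi_b-\rho_b$ is divisible by $q^{2j}$, and $q^{4j}w=0$. Expanding
the product, we get
$$W=\beta_0\Big(\prod_b\rho_b+\sum_b(\xi_b-\rho_b)\prod_{l\neq b}\rho_l\Big)w.$$
Given $\beta_0$ and all the $\rho_b$, this is a sum of independent
variables. Fix $0<\abs h\leq h_0$ and set
$z_b=h(\xi_b-\xi'_b)\big(\prod_{l\neq b}\rho_l\big)w$. By conditional
independence,
$$\big|\EE\big(\ee(hW)\mid\beta_0,\rho_1,\ldots,\rho_m\big)\big|^2
=\EE\Big(\prod_b\cos(2\pi\beta_0z_b)\ \Big|\ \beta_0,\rho_1,\ldots,\rho_m\Big).$$
By the Cauchy--Schwarz inequality, it follows that
\begin{equation}\label{cosines}
\abs{\EE\,\ee(hW)}^2\leq\EE\prod_b\cos\big(\pi\N{2\beta_0z_b}\big).
\end{equation}

The $q_n$ are powers of distinct primes, so $q$ is prime to $2h$ for large
$n$. It is also prime to the $\rho_l$. As $q^{3j}$ divides the order of
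$w$, we get $2z_b\neq 0$ for $b\in B$. Condition on all the pairs
$(\xi_b,\xi'_b)$. By \eqref{ordersmall}, Proposition \ref{nonconc} applies
to $\beta_0$ and $2z_b$, so each $b\in B$ satisfies
$\N{2\beta_0z_b}\leq\varepsilon$ with probability at most $\delta$. By
Markov's inequality, this happens for more than half of the elements of $B$
with probability at most $2\delta$. Now \eqref{cosines} and \eqref{choicem}
give
$$\abs{\EE\,\ee(hW)}^2\leq 4/m+2\delta+(\cos\pi\varepsilon)^{m/8}\leq 4\delta.$$
Hence $\EE\varphi(W)\leq\frac12$. For large $n$, we have $\varphi\geq 1$
within distance $q^{-4j}$ of $K$, and the proposition follows.
\end{proof}

\section{Inverse branches of typical points}
\label{branches}

Let $x,x'\in\Omega$, and suppose that $x_1-x'_1=u$, where $u$ is a small
real number. For $Q\in\Sigma$, the difference $x_{1/Q}-x'_{1/Q}$ is one of
the $Q$ points $(u+a)/Q$. In this section we show that, for a thin measure,
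it is typically $u/Q$, even for some $Q$ much larger than $1/\abs u$.

\begin{Prop}\label{together}
Let $\mu$ be a thin invariant probability measure. There are a Borel set
$E\subset\Omega$ with $\bar\mu(E)\geq\frac34$ and a sequence $(Q_n)$ in
$\Sigma$, tending to infinity, such that, for all large $n$:
\begin{enumerate}
\item[(i)] $Q_{n+1}/Q_n\in\Sigma$ and $Q_{n+1}\leq Q_n^{3/2}$;
\item[(ii)] whenever $x,x'\in E$ and $x_1-x'_1=u$ with
$\abs u\leq Q_n^{-1/6}$, we have $x_{1/Q_n}-x'_{1/Q_n}=u/Q_n$.
\end{enumerate}
\end{Prop}

We begin by constructing these objects. Set $c=5\cdot10^{-6}$ and
$\eta=c/1200$. Choose a thin set $U$ with $\mu(U)\geq 1-c^2/16$, and apply
Proposition \ref{spread} to $K=U-U$ and $\eta$. This gives $m$, $n_0$ and
the $j_n$. For $n>n_0$, set
$$Q_n=\prod_{n_0<i\leq n}q_i^{j_i}.$$
Since $j_i\geq 2$, we have $Q_n\geq\Pi_n$ for large $n$, and then
\begin{equation}\label{smallsteps}
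q_i^{j_i}\leq Q_n^\eta\qquad(n_0<i\leq n).
\end{equation}

Next we define a random walk on $\Lambda$. Take independent variables
$\epsilon_{i,b}$ and $Y_i$, for $i\geq 1$ and $0\leq b\leq m$, as follows.
Each $\epsilon_{i,b}$ is uniform on $\{0,1\}$. For $i\leq n_0$, we set
$Y_i=0$. For $i>n_0$, the variable $Y_i$ is geometric, with
$\PP(Y_i\geq k)=e^{-k/j_i}$ for integers $k\geq 0$. Let
$X_i=Y_i+\sum_b\epsilon_{i,b}$, let $(X'_i)$ be an independent copy of
$(X_i)$, and set
$$k_i=X_i-X'_i,\qquad\gamma_N=\Pi_{n_0}^{m+1}\prod_{i\leq N}q_i^{k_i}.$$
Note that $v_i(\gamma_N)\geq 0$ unless $n_0<i\leq N$. Finally, let
$$E=\{x\in\Omega\mid\PP(x_{\gamma_N}\notin U)\leq c\text{ for all }N\}.$$
By Lemma \ref{maximal}, $\bar\mu(E)\geq\frac34$.

The geometric laws are chosen so that, when $k_i$ crosses a given boundary,
it has a fixed chance of landing in the range covered by Proposition
\ref{spread}. This is the content of the

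\begin{Lem}\label{overshoot}
For $i>n_0$, we have $\Var k_i\leq 3j_i^2$ and, for every integer
$t\geq 0$,
$$\PP(k_i<-t)\leq 3e^{-t/j_i},\qquad
\PP(3j_i<-k_i-t\leq 4j_i)\geq\tfrac1{600}e^{-t/j_i}.$$
\end{Lem}

\begin{proof}
Write $j=j_i$. The variable $k_i$ is the sum of two independent terms. The
first is the difference $Z$ of two geometric variables. It satisfies
$$\PP(Z=k)=\tanh\big(\tfrac1{2j}\big)e^{-\abs k/j}
\geq\tfrac1{4j}e^{-\abs k/j},\qquad\PP(Z\leq-k)\leq e^{-k/j}$$
for all $k\in\Z$, and $\Var Z=1/(2\sinh^2\frac1{2j})\leq 2j^2$. The second
term has absolute value at most $m+1\leq j$, hence variance at most $j^2$.
This gives the first two bounds. Given the second term, the last event asks
$Z$ to take one of $j$ values, each of absolute value at most $t+5j$. Its
probability is at least $e^{-t/j}/(4e^5)$, and $4e^5<600$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{together}]
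Property (i) follows from \eqref{smallsteps}. Let $n$ be large, and let
$x$, $x'$ and $u$ be as in (ii). Set $y=x-x'$. By the definition of $E$,
\begin{equation}\label{staysinK}
\PP(y_{\gamma_N}\notin K)\leq 2c\quad\text{for all }N.
\end{equation}
Let $y^{(i)}$ and $t_i$ be given by Lemma \ref{leaves}. It suffices to
prove that $t_i\geq j_i$ for $n_0<i\leq n$. Suppose that this fails, and
set $\theta_i=e^{-t_i/j_i}$. Then $\sum_{n_0<i\leq n}\theta_i>1/e$.

We first choose a time at which the walk has a fair chance of having
crossed exactly one boundary. Let $N'\leq n$ be the least integer with
$\sum_{n_0<i\leq N'}\theta_i>\frac1{12}$. If $\theta_{N'}\geq\frac1{24}$,
set $N=N'$ and $J=\{N\}$. Otherwise, set $N=N'-1$ and let $J$ be the set of
indices $n_0<i\leq N$ with $t_i<\infty$. In both cases,
\begin{equation}\label{stopping}
\sum_{i\in J}\theta_i\geq\frac1{24},\qquad
\sum_{n_0<l\leq N,\ l\neq i}\theta_l\leq\frac1{12}\quad(i\in J).
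\end{equation}
For $i\in J$, let $F_i$ be the event that the following three conditions
hold:
\begin{enumerate}
\item[(a)] $3j_i<-k_i-t_i\leq 4j_i$;
\item[(b)] $k_l\geq-t_l$ for all $l\neq i$ with $n_0<l\leq N$;
\item[(c)] $\dist\big(y^{(i)}_{\gamma_N},K\big)>q_i^{-4j_i}$.
\end{enumerate}

Condition on (a). By independence, Lemma \ref{overshoot} and
\eqref{stopping}, condition (b) fails with probability at most $\frac14$.
To treat (c), write $\gamma_N=\beta_0\cdots\beta_m\gamma'$, where
$\beta_b=\prod_{l<i}q_l^{\epsilon_{l,b}}$. The $\beta_b$ are random
products of level $i-1$, independent of each other and of $\gamma'$, and
$v_i(\gamma')=k_i$. We have
$$y^{(i)}_{\gamma_N}=\beta_0\cdots\beta_m\,y^{(i)}_{\gamma'}.$$
By (a) and Lemma \ref{leaves}(ii), the order of $y^{(i)}_{\gamma'}$ divides
$q_i^{4j_i}$ and is divisible by $q_i^{3j_i}$. By Proposition \ref{spread},
applied conditionally on $\gamma'$, condition (c) fails with probability at
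most $\frac12$. Lemma \ref{overshoot} now gives
$\PP(F_i)\geq\theta_i/2400$. The events $F_i$ are disjoint, so
$$\PP\Big(\bigcup_{i\in J}F_i\Big)\geq\frac1{57600}>3c.$$

It remains to control the real part of $y$. The variable
$\sum_{n_0<i\leq N}k_i\log q_i$ has mean zero. By Lemma \ref{overshoot} and
\eqref{smallsteps}, its variance is at most
$$3\sum_{n_0<i\leq n}(j_i\log q_i)^2\leq 3\eta(\log Q_n)^2.$$
It therefore exceeds $\frac1{20}\log Q_n$ with probability at most
$1200\eta=c$. Outside this event, we have
$\gamma_N\leq\Pi_{n_0}^{2m+2}Q_n^{1/20}\leq Q_n^{1/12}$, provided $n$
exceeds a bound which does not depend on $x$ and $x'$. Then
$$\abs{\gamma_Nu}\leq Q_n^{-1/12}\leq q_i^{-4j_i}\qquad(i\in J).$$
On $F_i$, Lemma \ref{leaves} gives
$y_{\gamma_N}=\gamma_Nu+y^{(i)}_{\gamma_N}$. By (c), this point lies
outside $K$ whenever the last inequality holds. Thus
$\PP(y_{\gamma_N}\notin K)>2c$, which contradicts \eqref{staysinK}.
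\end{proof}

\section{The invariant measures of $\Sigma$}
\label{measures}

An arc of the circle can be refined in two ways: one may subdivide it, or
choose one of its inverse branches. For an invariant measure, the two
operations yield the same distribution of masses. Proposition
\ref{together} says that the second brings almost no information if the
first has just been performed. We will alternate them, in both possible
orders. In view of Lemma \ref{reduction}, Theorem \ref{main} follows from
the

\begin{Prop}\label{atom}
Every thin invariant probability measure has an atom.
\end{Prop}

Let $\mu$ be such a measure, and let $E$ and $(Q_n)$ be given by
Proposition \ref{together}. By property (i), we can extract from $(Q_n)$ a
sequence $(M_k)_{k\geq 0}$ of integers $\geq 2$, all satisfying (ii), with
$M_k^2\leq M_{k+1}\leq M_k^3$. The ratios $R_k=M_{k+1}/M_k$ belong to
$\Sigma$, and
\begin{equation}\label{ratios}
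R_{k-1}\geq M_k^{1/2}\geq M_{k+1}^{1/6}\qquad(k\geq 1).
\end{equation}
Let $\mathcal A_k$ be the partition of $\T$ into the arcs
$[a/M_k,(a+1)/M_k)$.

Let $\mathcal K$ be either the set of even positive integers or the set of
odd positive integers. For $k\geq 1$, set
$$D_k=\prod_{l\in\mathcal K,\ l<k}R_l,$$
and let $\mathcal P_k$ be the inverse image of $\mathcal A_k$ under the map
$\Omega\to\T$, $x\mapsto x_{1/D_k}$. We have the

\begin{Lem}\label{filtration}
For every $k\geq 1$, the partition $\mathcal P_{k+1}$ refines
$\mathcal P_k$. If $k\in\mathcal K$, two points of $E$ in the same cell of
$\mathcal P_k$ are in the same cell of $\mathcal P_{k+1}$.
\end{Lem}

\begin{proof}
If $k\notin\mathcal K$, then $D_{k+1}=D_k$ and $\mathcal A_{k+1}$ refines
$\mathcal A_k$. Suppose $k\in\mathcal K$. Then
$x_{1/D_k}=R_kx_{1/D_{k+1}}$, and multiplication by $R_k$ maps each arc of
$\mathcal A_{k+1}$ onto an arc of $\mathcal A_k$. This proves the first
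assertion.

Let $x,x'\in E$ be in the same cell of $\mathcal P_k$. Let $v$ be the real
difference between $x_{1/D_k}$ and $x'_{1/D_k}$, measured inside their
common arc. Then $x_1-x'_1=u$, with $u=D_kv$. Since $k-1\notin\mathcal K$,
the integer $M_k/D_k$ is a multiple of $R_{k-1}$, and \eqref{ratios} gives
$\abs u\leq D_k/M_k\leq M_{k+1}^{-1/6}$. By Proposition \ref{together},
$x_{1/M_{k+1}}-x'_{1/M_{k+1}}=u/M_{k+1}$. Multiplying by
$M_{k+1}/D_{k+1}\in\Sigma$, we get
$$x_{1/D_{k+1}}-x'_{1/D_{k+1}}=v/R_k.$$
So these two points come from the same inverse branch of multiplication by
$R_k$ on the common arc, and they lie in the same arc of
$\mathcal A_{k+1}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{atom}]
Suppose that $\mu$ has no atom. Fix $L>0$ and set
$$\Phi(k)=\int_\T\min\big(L,-\log\mu(\mathcal A_k(x))\big)\,\de\mu(x),$$
where $\mathcal A_k(x)$ is the arc containing $x$. We have
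$\Phi(1)\leq\log M_1$, by the usual bound for the entropy of a partition.
Since $\mu$ has no atom, $\Phi(k)\to L$ as $k\to\infty$.

For either choice of $\mathcal K$, set
$I_k(x)=-\log\bar\mu(\mathcal P_k(x))$. These functions are non-decreasing
in $k$. As every coordinate of $\Omega$ has law $\mu$, we have
$\Phi(k)=\int\min(L,I_k)\,\de\bar\mu$. At any point, the increments of
$\min(L,I_k)$ add up to at most $L$. Using this bound outside $E$, we get
\begin{equation}\label{half}
\sum_{k\in\mathcal K}\big(\Phi(k+1)-\Phi(k)\big)
\leq\frac L4+\sum_{k\in\mathcal K}\int_E(I_{k+1}-I_k)\,\de\bar\mu.
\end{equation}

Let $E_k$ be the union of the cells $P$ of $\mathcal P_k$ with
$\bar\mu(P\cap E)>0$. The sets $E_k$ decrease. If $k\in\mathcal K$ and $P$
is such a cell, Lemma \ref{filtration} shows that $P\cap E$ is contained in
a single cell $P^+$ of $\mathcal P_{k+1}$. Since $\log s\leq s-1$,
\begin{align*}
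\int_E(I_{k+1}-I_k)\,\de\bar\mu
&=\sum_P\bar\mu(P\cap E)\log\frac{\bar\mu(P)}{\bar\mu(P^+)}\\
&\leq\sum_P\big(\bar\mu(P)-\bar\mu(P^+)\big)
=\bar\mu(E_k)-\bar\mu(E_{k+1}).
\end{align*}
The last sum in \eqref{half} is therefore at most $1$.

The function $\Phi$ does not depend on $\mathcal K$. Adding \eqref{half}
for the even and for the odd integers, we obtain $L-\log M_1\leq L/2+2$.
Since $M_1$ does not depend on $L$, this is false for large $L$.
\end{proof}

\section{Finite orbits}
\label{orbits}

To deduce Theorem \ref{finite}, we only have to rule out an accumulation of
mass near rational points. Proposition \ref{nonconc} does this.

\begin{proof}[Proof of Theorem \ref{finite}]
Let $\nu$ be a weak-$*$ limit of periodic measures $\nu_M$ whose
denominators $M$ tend to infinity. It is an invariant probability measure.
Fix an integer $r\geq 1$ and $\delta>0$, and let $\varepsilon$ be given by
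Proposition \ref{nonconc}. If $M>r$ and $x$ is in the support of $\nu_M$,
the point $rx$ is non-zero and its order divides $M$. Choose $d$ with
$\Pi_{\lfloor d/8\rfloor}\geq M$, and let $\beta$ be a random product of
level $d$. By invariance,
$$\nu_M\{x\mid\N{rx}<\varepsilon\}
=\int_\T\PP(\N{\beta rx}<\varepsilon)\,\de\nu_M(x)\leq\delta.$$
This set is open, so $\nu$ satisfies the same bound. As $r$ and $\delta$
are arbitrary, $\nu$ gives no mass to the rational points. By Theorem
\ref{main}, it is Lebesgue measure. The theorem follows by compactness.
\end{proof}

\section{The three-dot system}
\label{threedot}

We end by observing that Theorem \ref{main} has no literal analogue in
characteristic $2$. The example is a classical one; see \cite{KS} and
\cite{Ein}.

Let $X$ be the group of $x\in(\Z/2\Z)^{\Z^2}$ with
$x_{k,l}+x_{k+1,l}+x_{k,l+1}=0$ for all $k,l$, and let $T$ and $S=1+T$ be
the two shifts. The dual group of $X$ is the integral domain
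$\mathbb F_2[t,t^{-1},(1+t)^{-1}]$. Hence every non-zero
$f\in\mathbb F_2[t]$ defines a surjective endomorphism $f(T)$ of $X$, which
plays the role of multiplication by an integer.

Let $X_0$ be the subgroup of those $x$ which vanish when $k$ and $l$ are
both odd. The map $x\mapsto(x_{2k,2l})$ is an isomorphism from $X_0$ onto
$X$. Its inverse is the substitution by triangles from which Quint builds
the Pascal graph \cite[\S~8]{Qui}. It conjugates $f(T)^2=f(T^2)$ to $f(T)$,
so every $f(T)^2$ preserves the Haar measure of $X_0$. Consider the average
of the Haar measures of $X_0$, $TX_0$, $SX_0$ and $TSX_0$. It has no atom
and is singular with respect to the Haar measure of $X$. Yet it is
invariant under $T$, $S$ and the squares of all irreducible polynomials in
$T$.

\end{document}
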